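# Hamiltonian circle actions with isolated fixed points are not determined by their fixed point data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a circle action with isolated fixed points on a closed six-manifold, together with infinitely many invariant symplectic forms, no two of which are equivariantly symplectomorphic. The forms have the same equivariant cohomology class and symplectomorphic reduced spaces at every level, and they are joined by paths of invariant symplectic forms. Exactly one of them is Kähler for an invariant complex structure.

This gives a negative answer to a uniqueness question left open by McDuff. Six is the first dimension in which such examples can occur, and we obtain them in every higher even dimension as well.

The examples are blow-ups along an invariant sphere which winds around the isotropy locus. We distinguish them by an intersection number of two vanishing cycles, taken in an abelian cover of a reduced space.

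## 1. Introduction

### 1.1. Background and problems

Much of a Hamiltonian torus action can be recovered from its fixed points. Delzant [De] proved that a symplectic toric manifold is determined by its moment polytope. Karshon [Ka] classified Hamiltonian circle actions on closed four-manifolds by a labelled graph. When the fixed points are isolated, this graph records their moment values and the isotropy spheres which join them. Holm, Kessler and Tolman [HKT] proved equivariant cohomological rigidity in the same dimension.

For circle actions with isolated fixed points in dimension six, the known results point the same way. Tolman and Weitsman [TW] showed that a semi-free action has the equivariant cohomology of the diagonal action on a product of spheres. Gonzalez [Go] initiated the study of uniqueness for semi-free actions, and his work was corrected and extended by Kessler and Wardenski [KW1, KW2]. Tolman [T2] determined the possible cohomology rings and Chern classes when $b_2=1$. McDuff [M2] then proved that the two exceptional cases in Tolman's list are determined by their fixed point data. She pointed out that her proof uses the small size of the reduced spaces, and that uniqueness might fail in general.

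**Question 1.1** (cf. [M2, Section 1.1]). Is a Hamiltonian circle action with isolated fixed points on a closed symplectic six-manifold determined, up to equivariant symplectomorphism, by its fixed point data?

One can make a positive answer more likely by adding data. Besides the weights and moment values, one may prescribe the isotropy submanifolds, the equivariant cohomology ring with its symplectic and Chern classes, or the reduced spaces.

The closest negative results that we know of concern other settings. Kessler and Wardenski [KW1, Section 2] found two non-isomorphic semi-free actions with the same local data, whose fixed components are spheres. Tall complexity one spaces carry a global invariant, the painting of Karshon and Tolman [KT], but closed tall spaces always have fixed surfaces. In the smooth category, Goertsches, Konstantis and Zoller [GKZ, Theorem 5.17] found two six-dimensional GKM manifolds with the same graph which are not equivariantly homeomorphic.

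### 1.2. Main results

We show that the answer to Question 1.1 is no, even if all of the above data and the equivariant diffeomorphism type are prescribed.

**Theorem 1.2.** *There is a closed connected six-manifold $M$ with an effective circle action with isolated fixed points, and there are invariant symplectic forms $\omega_0,\omega_1,\omega_2,\dots$ with moment maps $\Phi_0,\Phi_1,\Phi_2,\dots$, with the following properties.*

1. *The functions $\Phi_k$ agree on the fixed set, and the equivariant classes of the pairs $(\omega_k,\Phi_k)$ in $H^2_{S^1}(M;\mathbb R)$ are equal.*
2. *Any two of the $\omega_k$ are joined by a path of invariant symplectic forms. In particular, they have the same weights and equivariant Chern classes.*
3. *There are $t_-<t_+$ such that, for every $k$, the sets $\{\Phi_k<t_+\}$ and $\{\Phi_k>t_-\}$ are equivariantly symplectomorphic to $\{\Phi_0<t_+\}$ and $\{\Phi_0>t_-\}$ respectively, by maps which preserve the moment map.*
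4. *If $k\ne l$, no equivariant diffeomorphism carries $\Phi_k$ to $\Phi_l$. In particular, $(M,\omega_k)$ and $(M,\omega_l)$ are not equivariantly symplectomorphic.*

By (3), the reduced spaces of the $\omega_k$ are symplectomorphic at every level. Nevertheless, the forms differ in a classical geometric property.

**Theorem 1.3.** *In Theorem 1.2 one can arrange that $\omega_0$ is compatible with an invariant integrable complex structure, while no $\omega_k$ with $k\ge1$ is.*

The construction is as follows. An invariant sphere made of free orbits and two fixed points determines one point in each intermediate reduced space. As the level increases, we let this point run $k$ times around a loop $\gamma$, and we blow up the resulting sphere. Moving a ball around a loop before blowing it up is the ball-swapping construction of [Wu] (see also [LLW, Section 5]). Here the moment map plays the role of time. If $\gamma$ has infinite order in the homology of the complement of the isotropy locus, the vanishing cycles at the two ends of the sphere remember $k$.

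The difficulty is to find a manifold with *isolated* fixed points in which this can be done. The isotropy locus must create first homology at a level containing a fixed point away from that locus. We obtain such a manifold by resolving the sextic
$$x^2+y^3+z_1z_2z_3=0\quad\text{in }\mathbb P(3,2,1,2,3).$$
The loop $\gamma$ is homotopic to a meridian of an exceptional divisor. When the divisor is small, it does not reach the relevant level, and $\gamma$ is essential there. When it is larger, $\gamma$ becomes contractible in that level. This gives the paths in (2).

### 1.3. Further applications and remarks

**Corollary 1.4.** *For every $n\ge3$, some closed $2n$-manifold has an effective circle action with isolated fixed points which is Hamiltonian for infinitely many invariant symplectic forms with the following properties. The forms are equivariantly cohomologous and are joined by paths of invariant symplectic forms, but no two are equivariantly symplectomorphic.*

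*Proof.* For $n>3$, fix $r>n-3$. Let $\zeta\in S^1$ act on $M\times\mathbb{CP}^{n-3}$ by $\zeta^r$ on the first factor and with weights $0,1,\dots,n-3$ on the second. Use the forms $\omega_k\oplus\omega_{FS}$. The component of the $\mathbb Z_r$-fixed set which contains the minimum is a copy of $(M,\omega_k)$, and every equivariant symplectomorphism preserves it. ∎

Cohomologous symplectic forms which are deformation equivalent but not isotopic were first found by McDuff [M1], and simply connected examples are due to Smith and Ward [SW]. Those results use holomorphic curves. Theorem 1.2 is an equivariant counterpart with a topological proof.

The first Hamiltonian action with isolated fixed points and no invariant Kähler structure was found by Tolman [T1]. Her obstruction is read off from the moment images of the orbit type strata. Theorem 1.3 shows that no criterion of that kind can decide whether a given invariant form is equivariantly Kähler.

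Our invariant says nothing once the action is forgotten, so the following question remains open here.

**Question 1.5.** Are the forms $\omega_k$ symplectomorphic?

### 1.4. Outline of the paper

Section 2 defines the invariant. Section 3 constructs the forms $\omega_k$ from what we call an admissible family, and computes the invariant. Section 4 produces an admissible family on a resolution of the sextic, which proves Theorem 1.2. Section 5 proves Theorem 1.3.

We write $S^1=\{e^{2\pi i\theta}\}$ and $\iota_\xi\omega=-dH$, where $\xi$ generates the action. In an equivariant Darboux chart at a fixed point $p$ with weights $w_i$, we have $H=H(p)+\sum w_i\mu_i$, where $\mu_i=\pi|z_i|^2$. A point is called **free** if its stabilizer is trivial.

## 2. A twisted intersection number of two fixed points

Let $(M,\omega,H)$ be a closed connected Hamiltonian $S^1$-manifold of dimension six, with effective action and isolated fixed points.

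**Definition 2.1.** Two fixed points $p,q$ form a **consecutive pair** if $p$ has Morse index $2$, $q$ has Morse index $4$, $H(p)<H(q)$, and there is no other fixed point in $H^{-1}[H(p),H(q)]$.

Given such a pair, let $N$ be the union of those components of the submanifolds $M^{\mathbb Z_r}$, $r\geq2$, which contain neither $p$ nor $q$. For $H(p)<t<H(q)$, put
$$X_t=(H^{-1}(t)\setminus N)/S^1,\qquad \Gamma=H_1(X_t;\mathbb Z)/\mathrm{Torsion}.$$
The level set is connected, and $N$ meets it in codimension at least two. Hence $X_t$ is a connected oriented four-orbifold. We write $\Gamma$ multiplicatively, and denote the corresponding covering space by $\widetilde X_t$. It is an oriented rational homology manifold, so $H_2(\widetilde X_t;\mathbb Q)$ has an intersection form.

Choose an invariant Riemannian metric. The gradient flow of $H$ preserves every component of every $M^{\mathbb Z_r}$, so it identifies the spaces $X_t$ with one another. For the same reason, the ascending manifold $W^+(p)$ and the descending manifold $W^-(q)$ are disjoint from $N$. Both have dimension four, and the complex structures of the weight spaces orient them. The **vanishing cycles**
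$$E_p=(W^+(p)\cap H^{-1}(t))/S^1,\qquad E_q=(W^-(q)\cap H^{-1}(t))/S^1$$
are weighted projective lines. They are therefore topologically embedded spheres in $X_t$, and they have lifts $\widetilde E_p,\widetilde E_q$.

**Definition 2.2.** Set
$$\Lambda(p,q)=\sum_{g\in\Gamma}(\widetilde E_p\cdot g\widetilde E_q)\,g\ \in\ \mathbb Q[\Gamma].$$
Let $d(p,q)$ be the largest divisibility in $\Gamma$ of an element $g^{-1}g'$, where $g\neq g'$ lie in the support of $\Lambda(p,q)$. Put $d(p,q)=0$ if the support has fewer than two elements.

The sum is finite because the spheres are compact. It is the usual intersection number over a group ring [Wa, Chapter 5].

**Lemma 2.3.** *The number $d(p,q)$ is independent of all choices. It is preserved by equivariant diffeomorphisms which intertwine the moment maps.*

*Proof.* The gradient flow gives independence of $t$. A change of lifts multiplies $\Lambda(p,q)$ by an element of $\Gamma$, which does not affect $d(p,q)$. Any two invariant metrics are joined by a path of such metrics, along which $E_p$ and $E_q$ move by homotopies in $X_t$.

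An equivariant diffeomorphism which intertwines the moment maps preserves the Morse indices and the set $N$, and it transports invariant metrics. It therefore carries $\Lambda(p,q)$ to the corresponding element, up to sign and translation, by an isomorphism of the groups $\Gamma$. ∎

## 3. Twisted blow-ups

The goal of this section is to reduce Theorem 1.2 to the existence of the following object.

**Definition 3.1.** Let $W$ be a closed connected six-manifold with an effective circle action with isolated fixed points. Let $(\Omega_\lambda,H_\lambda)$, $\lambda\in[0,1]$, be a smooth family of invariant symplectic forms and moment maps. Denote the set of free points of $H_\lambda^{-1}(0)$ by $F_\lambda$. The family is **admissible** if the following conditions hold.

- **(A1)** There is a fixed point $o$ with weights $(1,n,-m)$, where $n\ge2$ and $m\geq1$. It is the center of an open equivariant Darboux ball $U$ on which $(\Omega_\lambda,H_\lambda)$ is independent of $\lambda$. Moreover $H_\lambda(o)=0$, and $o$ is the only fixed point in $H_0^{-1}(0)$.
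- **(A2)** There is a smooth family of loops $\gamma_\lambda$ in $F_\lambda$, with a common base point in $U$, such that $\gamma_1$ is contractible in $F_1$.
- **(A3)** There are a number $\eta>0$, a union $N_0\not\ni o$ of components of the submanifolds $W^{\mathbb Z_r}$, $r\ge2$, and a continuous invariant function
$$f:\{|H_0|<\eta\}\setminus N_0\to\mathbb C^*,$$
such that $f\circ\gamma_0$ has nonzero winding number.

**Proposition 3.2.** *Every admissible family gives rise to a manifold $M$ and forms $\omega_k$ as in Theorem 1.2.*

### 3.1. A toric model near the fixed point

Choose a small ball $U'\subset U$ centered at $o$. We require its closure to lie in $\{|H_0|<\eta\}$, and to miss $N_0$, all the loops $\gamma_\lambda$, and a based null-homotopy of $\gamma_1$. Near this closure $f$ has an invariant logarithm. Cutting the logarithm off, we may assume that $f$ is constant on $U'$.

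The ball $U$ carries the standard $T^3$-action. We perform toric blow-ups inside $U'$ by symplectic cutting [Le]. They are the same for all $\lambda$, and each is taken sufficiently small compared with the previous one.

Blowing up a point with weights $(1,n,-m)$, $n\ge 3$, gives three isolated fixed points on distinct levels. Their weights are
$$(1,\,n-1,\,-m-1),\qquad (n,\,1-n,\,-m-n),\qquad(-m,\,m+1,\,m+n).$$
After $n-2$ such blow-ups, we obtain a fixed point with weights $(1,2,-m)$, for a new value of $m$. Its level $c$ is as close to $0$ as we wish, and for $\lambda=0$ it is the only fixed point on that level. In toric coordinates $\mu_1,\mu_2,\mu_3\geq0$ at this point,
$$H=c+\mu_1+2\mu_2-m\mu_3 .$$

Blow up once more by the cut $\mu_1+\mu_2+\mu_3\ge\varepsilon$. Call the result $W'$, and keep the notation $(\Omega_\lambda,H_\lambda)$. The function $f$ extends over the blown-up region as a constant. In the toric chart of $W'$, the divisors
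$$A=\{\mu_3=0\},\qquad B=\{\mu_1+\mu_2+\mu_3=\varepsilon\}$$
meet transversely in an invariant sphere $S$. The moment image of $S$ is $[c+\varepsilon,c+2\varepsilon]$. The circle acts on $S$ with weight $2-1=1$, so $S$ is free away from its poles. The function
$$\nu=\mu_1+\mu_2+2\mu_3-\varepsilon$$
is nonnegative and vanishes exactly on $S$. It generates a circle action with weights $(1,1)$ on the normal bundle of $S$.

For small $\delta>0$, the cut $\nu\geq\delta$ is the blow-up of $W'$ along $S$. The chart then contains the following five fixed points.

| $(\mu_1,\mu_2,\mu_3)$ | $H-c$ | weights |
|---|---|---|
| $(0,0,\varepsilon)$ | $-m\varepsilon$ | $(-m,\ m+1,\ m+2)$ |
| $(\varepsilon-\delta,0,\delta)$ | $\varepsilon-(m+1)\delta$ | $(1,\ -m-1,\ m+2)$ |
| $p=(\varepsilon+\delta,0,0)$ | $\varepsilon+\delta$ | $(1,\ 1,\ -m-2)$ |
| $q=(0,\varepsilon-\delta,\delta)$ | $2\varepsilon-(m+2)\delta$ | $(-1,\ -m-2,\ m+4)$ |
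| $(0,\varepsilon+\delta,0)$ | $2\varepsilon+2\delta$ | $(-1,\ 2,\ -m-4)$ |

All five are isolated. For $\lambda=0$, the points $p,q$ form a consecutive pair.

Set $t=c+\frac32\varepsilon$, and choose a point $s_0\in S$ on the level $t$. Since $t$ is close to $0$, gradient flow moves the loops $\gamma_\lambda$ and the null-homotopy to the level $t$. We use metrics which are independent of $\lambda$ near the base point, so the base point remains common.

Inside the blown-up ball $U$, the free part of the level $t$ is connected. Indeed, the preimage of the interior of a convex slice of the moment image is a connected dense subset. We can therefore move the base point to $s_0$ along a path which is independent of $\lambda$.

Finally, append the null-homotopy to the family, keeping the form $\Omega_1$ fixed, and reparametrize. We arrive at a smooth family of loops $\gamma_\lambda(s)$, $s\in\mathbb R/\mathbb Z$, in the free part of $H_\lambda^{-1}(t)\subset W'$, such that
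$$\gamma_\lambda(s)=s_0\quad\text{if $s$ is near $0$ or $\lambda$ is near $1$.}\tag{3.1}$$
The winding number of $f\circ\gamma_0$ is still nonzero.

### 3.2. Suspending a loop of embeddings

The next lemma allows us to wind a neighborhood of $S$ any number of times without making it thinner.

**Lemma 3.3.** *Let $(R,\omega_R,h)$ be a compact Hamiltonian $S^1$-manifold, possibly with boundary and corners. Let $\varphi_s:R\to(W',\Omega,H)$, $s\in\mathbb R$, be a smooth family of equivariant symplectic embeddings with $H\circ\varphi_s=h$. Suppose that*
$$\varphi_s^*(\iota_{\partial_s\varphi_s}\Omega)=dK_s$$
*for a smooth family of invariant functions $K_s$. Given a smooth function $\sigma:\mathbb R\to\mathbb R$, put*
$$\vartheta=-\sigma'(h)K_{\sigma(h)},\qquad \varphi^\sigma(z)=e^{2\pi i\vartheta(z)}\cdot\varphi_{\sigma(h(z))}(z).$$
*Then $\varphi^\sigma$ is an equivariant symplectic embedding, and $H\circ\varphi^\sigma=h$.*

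*Proof.* Equivariance and the last identity are clear. The map $z\mapsto\varphi_{\sigma(h(z))}(z)$ pulls $\Omega$ back to
$$\omega_R+\sigma'(h)\,dh\wedge dK_{\sigma(h)}.$$
Rotation by $\vartheta$ adds the term
$$d\vartheta\wedge(-dh)=\sigma'(h)\,dK_{\sigma(h)}\wedge dh.$$
Hence $\varphi^\sigma$ is symplectic. If $\varphi^\sigma(z)=\varphi^\sigma(z')$, then $h(z)=h(z')$. Since $\varphi_{\sigma(h(z))}$ is equivariant and injective, $z$ and $z'$ lie on the same orbit. Thus $\vartheta(z)=\vartheta(z')$, and $z=z'$. ∎

Let $I=[t_-,t_+]=[t-\rho,t+\rho]$, with $\rho<\varepsilon/4$. The local model for a neighborhood of a free orbit is
$$R=B^4(r)\times S^1\times I,\qquad\omega_R=\omega_{\mathrm{std}}+dh\wedge d\theta,$$
where $h$ is the coordinate on $I$. Fix an equivariant symplectic embedding $j$ of $R$ into the toric chart, with $H\circ j=h$ and $j(0,1,t)=s_0$.

The cylinder $[0,1]\times\mathbb R/\mathbb Z$ deformation retracts onto $\{s=0\}\cup\{\lambda=1\}$. By (3.1), we can therefore choose symplectic frames of the reduced tangent spaces at the points $\gamma_\lambda(s)$ which agree with the frame of $j$ near this subset.

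We now apply the equivariant local normal form with parameters. Choose equivariant tubular neighborhoods with these frames, equal to $j$ near the same subset, and correct them by Moser's argument. The correction is trivial for those parameters where the map is already $j$. After shrinking $r$ and $\rho$, we obtain a smooth family of equivariant symplectic embeddings
$$j_{\lambda,s}:R\to(W',\Omega_\lambda),\qquad H_\lambda\circ j_{\lambda,s}=h,\qquad j_{\lambda,s}(0,1,t)=\gamma_\lambda(s).$$
This family is $1$-periodic in $s$, and it equals $j$ when $s\in\mathbb Z$ or $\lambda=1$.

The one-form $j_{\lambda,s}^*(\iota_{\partial_sj_{\lambda,s}}\Omega_\lambda)$ is closed and invariant. It vanishes on the orbits because $H_\lambda\circ j_{\lambda,s}$ is independent of $s$. Since $R/S^1$ is contractible, it has a unique invariant primitive $K_{\lambda,s}$ vanishing at $(0,1,t)$. So Lemma 3.3 applies for each $\lambda$.

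Shrink $\rho$ again, and then choose $\delta_0>0$ so small that the tube $\mathcal T=\{\nu\le\delta_0\}$ satisfies
$$\mathcal T\cap H^{-1}(I)\subset j\big(B^4(r/2)\times S^1\times I\big).$$
Let $\sigma:\mathbb R\to[0,1]$ be a smooth function equal to $0$ near $(-\infty,t_-]$ and to $1$ near $[t_+,\infty)$. For each integer $k\ge0$, define $\psi_{k,\lambda}:\mathcal T\to(W',\Omega_\lambda)$ by
$$\psi_{k,\lambda}=\begin{cases}j_\lambda^{\,k\sigma}\circ j^{-1}&\text{on }\mathcal T\cap H^{-1}(I),\\ \text{the inclusion}&\text{elsewhere.}\end{cases}$$
The two formulas agree near the levels $t_\pm$. The map preserves the moment map and is injective on each level, so it is an equivariant symplectic embedding. It is the inclusion if $k=0$ or $\lambda=1$. Note that $\mathcal T$ does not depend on $k$.

Fix $\delta<\delta_0$ with $(m+2)\delta<\varepsilon/4$, so that $H(p)<t_-<t_+<H(q)$.

**Definition 3.4.** The **twisted blow-up** $M_{k,\lambda}$ is the symplectic cut of $(W',\Omega_\lambda)$ obtained by removing $\psi_{k,\lambda}(\{\nu<\delta\})$ and collapsing the orbits of the $\nu$-action on the boundary. We write $(M_k,\omega_k,\Phi_k)$ for $M_{k,0}$.

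The twisting takes place among free points. Hence the non-free loci of the $M_k$ are identified with one another, and the moment values at the fixed points do not depend on $k$. Each $M_k$ has isolated fixed points and contains the consecutive pair $p,q$.

**Lemma 3.5.** *The $M_k$ can be identified with a single $S^1$-manifold $M$ in such a way that (1), (2) and (3) of Theorem 1.2 hold.*

*Proof.* For fixed $k$, the manifolds $M_{k,\lambda}$ form a smooth bundle over $[0,1]$ with a fibrewise circle action. An invariant connection trivializes it. The fibre $M:=M_{k,1}$, with its symplectic form, is independent of $k$. This gives the identifications, and proves (2).

The fixed points are constant in $\lambda$, so the $\Phi_k$ agree on the fixed set of $M$. Restriction to the fixed set is injective on $H^*_{S^1}(M;\mathbb R)$ by Kirwan's theorem [Ki]. This proves (1).

For (3), take $\lambda=0$. Let $\chi$ be a compactly supported function on the interior of $B^4(r)$ which equals $1$ near $B^4(r/2)$. Extend the invariant functions $(\chi K_{0,s})\circ j_{0,s}^{-1}$ by zero to $H_0^{-1}(I)$. The vector fields which are $\Omega_0$-dual to their differentials generate an equivariant symplectic isotopy $g_s$ of $H_0^{-1}(I)$, defined for $s\in\mathbb R$. It preserves $H_0$, and $g_s\circ j=j_{0,s}$ on $B^4(r/2)\times S^1\times I$.

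By Lemma 3.3, $g^{k\sigma}$ is an equivariant symplectomorphism of $H_0^{-1}(I)$. It is the identity near the level $t_-$, and it restricts to $\psi_{k,0}$ on the tube. Extend it by the identity to lower levels. It then descends to an isomorphism $\{\Phi_0<t_+\}\to\{\Phi_k<t_+\}$. In the same way, $g^{k(\sigma-1)}$ gives an isomorphism $\{\Phi_0>t_-\}\to\{\Phi_k>t_-\}$. ∎

### 3.3. Computation of the invariant

From now on $\lambda=0$. The set $N$ associated with $p,q$ is the same in all the $M_k$, and it contains $N_0$. Over $I$ we may also regard it as a subset of $W'$. Put
$$Y_k=(\Phi_k^{-1}(I)\setminus N)/S^1,\qquad Y'=(H_0^{-1}(I)\setminus N)/S^1 .$$
Gradient flow makes both spaces products over $I$. Let $a_k\subset Y'$ be the arc traced by $\psi_{k,0}(S)$. By construction, $a_k$ followed by the reverse of $a_0$ is freely homotopic to $\gamma_0^k$.

Each level of $Y_k$ is the ordinary blow-up of the same level of $Y'$ at the smooth point which lies on $a_k$. Collapsing the exceptional spheres gives a level-preserving map $Y_k\to Y'$, which is an isomorphism on fundamental groups. Thus
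$$\Gamma=H_1(Y';\mathbb Z)/\mathrm{Torsion}$$
for every $k$. Let $\gamma\in\Gamma$ be the class of $\gamma_0$. The function $f$ is defined on $Y'$, so (A3) gives $\gamma\neq1$.

**Lemma 3.6.** *For suitable lifts, $\Lambda(p,q)=1-\gamma^k$ in $M_k$.*

*Proof.* We first locate the vanishing cycles. In $M_0$, use a metric which is $T^3$-invariant in the toric chart. The proper transform of $A$ is invariant under the gradient flow. It has its minimum at $p$, and has no other fixed point up to the level $t_+$. So up to that level it coincides with $W^+(p)$. Likewise, the proper transform of $B$ coincides with $W^-(q)$ down to the level $t_-$. In particular, $A$ and $B$ miss $N$ over $I$.

The manifold $M_k$ agrees with $M_0$ on levels $\le t_-$ and on levels $\ge t_+$, and we use the same metric there. Consequently, in $M_k$, the cycle $E_p$ at level $t_-$ is the proper transform of the reduction of $A$. The cycle $E_q$ at level $t_+$ is the proper transform of the reduction of $B$.

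Now pass to the $\Gamma$-covers $\widetilde Y_k\to\widetilde Y'$. Their second homology groups carry the intersection form of any one level. Fix a lift $\tilde a_0$ of $a_0$. The images of $A$ and $B$ in $Y'$ are copies of $S^2\times I$ containing $a_0$. Let $\widetilde A,\widetilde B\in H_2(\widetilde Y';\mathbb Q)$ be the classes of the spheres in the lifts which contain $\tilde a_0$. On each level, the reductions of $A$ and $B$ meet only at the point of $a_0$, and they do so transversely and positively. Therefore
$$\widetilde A\cdot g\widetilde B=\begin{cases}1&g=1,\\0&g\ne1.\end{cases}$$

Let $\tilde a_k$ be the lift of $a_k$ with the same lower endpoint as $\tilde a_0$. Let $e_g\in H_2(\widetilde Y_k;\mathbb Q)$ be the class of the exceptional sphere over a point of $g\tilde a_k$. There is an orthogonal decomposition
$$H_2(\widetilde Y_k;\mathbb Q)=H_2(\widetilde Y';\mathbb Q)\oplus\bigoplus_{g\in\Gamma}\mathbb Q\,e_g,\qquad e_g\cdot e_g=-1 .$$
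The lower endpoint of $\tilde a_0$ lies on $\tilde a_k$, while its upper endpoint lies on $\gamma^{-k}\tilde a_k$. Reading off $\widetilde E_p$ at level $t_-$ and $\widetilde E_q$ at level $t_+$, we find
$$[\widetilde E_p]=\widetilde A-e_1,\qquad[\widetilde E_q]=\widetilde B-e_{\gamma^{-k}} .$$
Hence $\widetilde E_p\cdot g\widetilde E_q=\widetilde A\cdot g\widetilde B+e_1\cdot e_{g\gamma^{-k}}$, which gives the formula. ∎

*Proof of Proposition 3.2.* By Lemma 3.5, only (4) remains. Let $d_0\geq1$ be the divisibility of $\gamma$ in the finitely generated free abelian group $\Gamma$. Lemma 3.6 gives $d(p,q)=kd_0$ in $M_k$.

An equivariant diffeomorphism carrying $\Phi_k$ to $\Phi_l$ must preserve $p$ and $q$, since each is the only fixed point on its level. Lemma 2.3 then gives $k=l$. An equivariant symplectomorphism preserves the moment map up to a constant, and that constant is zero because $\min\Phi_k=\min\Phi_l$. ∎

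## 4. An admissible family on a resolved sextic

Give the coordinates $x,y,z_1,z_2,z_3$ the degrees $3,2,1,2,3$, and consider
$$Z=\{x^2+y^3+z_1z_2z_3=0\}\subset\mathbb P(3,2,1,2,3).$$
The torus $T=\{(t_1,t_2,t_3)\in(S^1)^3:t_1t_2t_3=1\}$ acts by $z_i\mapsto t_iz_i$. We write its characters additively as $\chi_1,\chi_2,\chi_3$, so that $\chi_1+\chi_2+\chi_3=0$.

The $T$-fixed points of $Z$ are $o=[1:-1:0:0:0]$ and the three points $P_i$ at which only $z_i$ is nonzero. The affine cone over $Z$ is singular only along the three $z_i$-axes. A nonzero point of the cone with nontrivial $\mathbb C^*$-stabilizer lies in the $(y,z_2)$-plane or the $(x,z_3)$-plane, and so again on one of these axes. Thus $Z$ is smooth away from the $P_i$. The tangent characters at $o$ are $\chi_1,\chi_2,\chi_3$.

### 4.1. A resolution with isolated fixed points

An arbitrary equivariant resolution may contain fixed curves, so we describe one explicitly.

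**Lemma 4.1.** *There is a $T$-equivariant projective resolution $\pi:W\to Z$ such that $W^T$ is finite. It is a composition of weighted blow-ups of points lying over the $P_i$, and over $P_1$ it is the ordinary blow-up.*

*Proof.* Recall the toric description of the blow-up of $\mathbb C^d/\mathbb Z_r(a_1,\dots,a_d)$ with weights $\frac1r(a_1,\dots,a_d)$. Its exceptional divisor is $\mathbb P(a_1,\dots,a_d)$. Its $i$-th chart is $\mathbb C^d/\mathbb Z_{a_i}(a_1,\dots,-r,\dots,a_d)$, with $-r$ in the $i$-th place, and the map is given by
$$x_i\mapsto x_i^{a_i/r},\qquad x_l\mapsto x_lx_i^{a_l/r}\quad(l\ne i).$$
We use the same letters for the coordinates in every chart.

Suppose $T$ acts on the original coordinates with rational characters $c_l$. The characters in the $i$-th chart are then $rc_i/a_i$ and $c_l-a_lc_i/a_i$. The exceptional divisor has finitely many fixed points provided that
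$$\text{the characters }c_l/a_l\text{ are pairwise distinct.}\tag{4.1}$$
In particular, consider a point $\mathbb C^3/\pm1$ whose three characters are distinct. The blow-up with weights $\frac12(1,1,1)$ resolves it and creates finitely many fixed points. We call such a point **harmless**.

Near $P_i$, set $z_i=1$, and denote the other two $z$-coordinates, in increasing order, by $u$ and $v$. Then $Z$ is
$$\{uv+x^2+y^3=0\}/\mathbb Z_i .$$
Put $\alpha=-\chi_i/i$. The characters of $(x,y,u,v)$ are
$$(3\alpha,\ 2\alpha,\ \beta,\ 6\alpha-\beta),$$
where $\beta=\chi_j+j\alpha$ if $u=z_j$. The characters $\alpha$ and $\beta$ are linearly independent.

*The point $P_1$.* The ordinary blow-up satisfies (4.1). The equations in the $x$-, $y$- and $u$-charts are
$$uv+1+xy^3=0,\qquad uv+x^2+y=0,\qquad v+x^2+uy^3=0,$$
and the $v$-chart is symmetric to the $u$-chart. All of them are smooth.

*The point $P_2$.* For $l\ge1$, consider
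$$\{uv+x^2+y^l=0\}/\mathbb Z_2(1,0,1,1),$$
with characters $(l\alpha,2\alpha,\beta,2l\alpha-\beta)$. The point $P_2$ is the case $l=3$.

If $l\geq2$, blow up with weights $\frac12(1,2,1,1)$. The ratios $l\alpha,\alpha,\beta,2l\alpha-\beta$ are distinct, so (4.1) holds. The $x$- and $u$-charts are the smooth hypersurfaces
$$uv+1+x^{l-1}y^l=0,\qquad v+x^2+u^{l-1}y^l=0$$
in $\mathbb C^4$, and the $v$-chart is symmetric to the $u$-chart. The $y$-chart has the original form, with $(l,\beta)$ replaced by $(l-1,\beta-\alpha)$.

When $l=1$, we eliminate $y$. This leaves $\mathbb C^3/\pm1$ with characters $\alpha,\beta,2\alpha-\beta$, which is harmless.

*The point $P_3$.* A generator of $\mathbb Z_3$ acts on $(x,y,u,v)$ with weights $(0,1,2,1)$. Blow up with weights $\frac13(3,1,2,1)$. The ratios $\alpha,2\alpha,\beta/2,6\alpha-\beta$ are distinct. The $y$- and $v$-charts are the smooth hypersurfaces
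$$uv+1+x^2y=0,\qquad u+y^3+vx^2=0 .$$

The $u$-chart is $\{v+y^3+ux^2=0\}/\pm1$. Eliminating $v$ gives $\mathbb C^3/\pm1$ with characters
$$3\alpha-\tfrac32\beta,\qquad 2\alpha-\tfrac12\beta,\qquad\tfrac32\beta,$$
which is harmless.

The $x$-chart is $\{uv+y^3+x=0\}/\mathbb Z_3(0,1,2,1)$. Eliminating $x$ gives $\mathbb C^3/\mathbb Z_3(1,2,1)$ with characters $\alpha,\beta',3\alpha-\beta'$, where $\beta'=\beta-2\alpha$. Blow this up with weights $\frac13(1,2,1)$. Again (4.1) holds. The only remaining singularity is $\mathbb C^3/\pm1$ with characters
$$\alpha-\tfrac12\beta',\qquad\tfrac32\beta',\qquad3\alpha-\tfrac32\beta',$$
which is harmless.

Resolving the harmless points gives $W$. The variety $Z$ has finitely many fixed points, and so does the exceptional set of each step. Hence $W^T$ is finite. ∎

Let $\mathcal E=\pi^{-1}\{P_1,P_2,P_3\}$. The part of $\mathcal E$ over $P_1$ is the quadric cone
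$$G=\{uv+x^2=0\}\subset\mathbb P^3 .$$

### 4.2. The Kähler forms and the circle

Let $\omega_Z$ be a multiple of the Fubini–Study form of an equivariant projective embedding of $Z$, scaled to represent $c_1(\mathcal O(6))$. By cutting off the higher order terms of an invariant local potential, we make it flat near $o$, in holomorphic coordinates which diagonalize $T$. The form $\pi^*\omega_Z$ is semipositive, and it is positive away from $\mathcal E$.

Since $\pi$ is a composition of weighted blow-ups, there is an effective divisor $D$ supported on $\mathcal E$ such that $-D$ is $\pi$-ample. Let $e\geq1$ be the coefficient of $G$ in $D$. Choose an invariant metric on $\mathcal O(-D)$ which has positive curvature near $\mathcal E$, and for which the canonical meromorphic section has norm one near $o$. Let $\Theta$ be its Chern form. Then
$$\Omega^\kappa=\pi^*\omega_Z+\kappa\Theta$$
is a $T$-invariant Kähler form for all small $\kappa>0$. These forms agree on a holomorphic Darboux ball $U$ centered at $o$.

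For $n\ge 8$ with $n\equiv2\pmod 6$, consider the circle
$$\zeta\mapsto(\zeta,\ \zeta^n,\ \zeta^{-n-1})\in T .$$
Its moment map for $\Omega^\kappa$, normalized to vanish at $o$, has the form $H^\kappa=H_Z\circ\pi+\kappa h_\Theta$. Here $h_\Theta=0$ on $U$. Since $h_\Theta$ depends linearly on the generator of the circle, we have $|h_\Theta|\le Cn$ for a constant $C$ independent of $n$.

The invariant curve through $o$ on which $z_i$ is the only nonzero $z$-coordinate ends at $P_i$ and has $\omega_Z$-area $6/i$. Multiplying this area by the weight of $z_i$ gives
$$H_Z(P_1)=6,\qquad H_Z(P_2)=3n,\qquad H_Z(P_3)=-2(n+1).\tag{4.2}$$
At $P_1$, the circle acts on $u$ and $v$ with weights $n-2$ and $-n-4$. The blow-up of $P_1$ has size $\kappa e$. So at the two corresponding fixed points of $G$, the function $H^\kappa$ takes the values
$$6+\kappa e(n-2)\qquad\text{and}\qquad 6-\kappa e(n+4).\tag{4.3}$$

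We now make three choices, in this order.

1. Fix $\kappa_1\le1/C$ such that $\Omega^\kappa$ is Kähler for $0<\kappa\le\kappa_1$.
2. Fix $n$ as above, such that $\kappa_1e(n+4)>6$ and the circle has the same fixed points as $T$. This is possible because each of the finitely many tangent characters at $W^T$ vanishes on $(1,n,-n-1)$ for at most one $n$.
3. Fix $\kappa_0\in(0,\kappa_1)$ so small that $H^{\kappa_0}$ has no zero on $\mathcal E$. This is possible by (4.2).

Put $(\Omega_\lambda,H_\lambda)=(\Omega^\kappa,H^\kappa)$, where $\kappa=(1-\lambda)\kappa_0+\lambda\kappa_1$.

**Proposition 4.2.** *The family $(W,\Omega_\lambda,H_\lambda)$ is admissible.*

*Proof.* The weights at $o$ are $(1,n,-n-1)$, so the action is effective. All other fixed points lie in $\mathcal E$, where $H_0\neq0$. This proves (A1).

To construct the loops, let
$$\mathcal V=Z\cap\{xyz_1z_2z_3\ne0\},$$
regarded as a connected open subset of $W$. The rational function $z_1y/x$ has weight one and is a unit on $\mathcal V$. Hence every point of $\mathcal V$ is free.

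The circle action extends to a $\mathbb C^*$-action. The $\mathbb R_{>0}$-orbit of a point of $\mathcal V$ stays in $\mathcal V$, and its image in $Z$ runs from $P_3$ to $P_2$. This orbit is a gradient line of every $H_\lambda$. By (4.2) and the bound $|\kappa h_\Theta|\le n$, the function $H_\lambda$ is negative over $P_3$ and positive over $P_2$. So the orbit crosses $H_\lambda^{-1}(0)$ exactly once, and does so transversely. This defines retractions
$$r_\lambda:\mathcal V\to\mathcal V\cap H_\lambda^{-1}(0)\subset F_\lambda,$$
which depend smoothly on $\lambda$. In particular, $\mathcal V\cap H_1^{-1}(0)$ is connected.

By (4.3), $H_1$ takes both signs on $G$. It therefore vanishes at some point $g$ of the connected dense subset $G\cap\{xyuv\ne0\}$. The function $z_1y/x$ is a unit near $g$, so $g$ is free. Since $G$ is an invariant complex submanifold near $g$, the restriction $dH_1|_{T_gG}$ is nonzero.

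Hence there is a small disc in $F_1$ which meets $G$ transversely at $g$ and otherwise lies in $\mathcal V$. Join its boundary to a point of $U$ by a path in $\mathcal V\cap H_1^{-1}(0)$. Call the resulting based loop $\gamma_1$, and set $\gamma_\lambda=r_\lambda\circ\gamma_1$. The base point does not move, because $H_\lambda$ is independent of $\lambda$ on $U$. The loop $\gamma_1$ is contractible in $F_1$, so (A2) holds.

For (A3), let $N_2$ and $N_3$ be the proper transforms of the irreducible surfaces $Z\cap\{x=0\}$ and $Z\cap\{y=0\}$. Since $n\equiv2\pmod6$, the element $-1\in S^1$ acts on $(z_1,z_2,z_3)$ by $(-1,1,-1)$. On $\{x=0\}$ this is the weighted scaling by $-1$, so it fixes $N_2$ pointwise. Similarly, a cube root of unity $\zeta$ acts by $(\zeta,\zeta^2,1)$ and fixes $N_3$ pointwise. The fixed sets $W^{\mathbb Z_2}$ and $W^{\mathbb Z_3}$ are smooth proper subvarieties, so the surfaces $N_2$ and $N_3$ are components of them. Neither contains $o$.

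Put
$$N_0=N_2\cup N_3,\qquad f=x^2/y^3 .$$
For small $\eta$, the set $\{|H_0|<\eta\}$ misses $\mathcal E$. On this set, $f$ has no zeros or poles outside $N_0$. Both $x$ and $y$ vanish to order one along $G$, so $f$ has a simple pole there, and $f\circ\gamma_1$ has winding number $\pm1$. Finally, $f$ is $\mathbb C^*$-invariant, so $f\circ\gamma_0=f\circ\gamma_1$. This proves (A3). ∎

Theorem 1.2 follows from Propositions 3.2 and 4.2.

## 5. Invariant Kähler structures

It remains to prove Theorem 1.3. We begin with the obstruction.

**Lemma 5.1.** *In the setting of Section 2, suppose that $\omega$ is compatible with an invariant integrable complex structure. Then either $\Lambda(p,q)$ has at most one nonzero term, or all of its coefficients are nonnegative.*

*Proof.* Use the Kähler metric. The gradient flow is then holomorphic, and $W^+(p)$ and $W^-(q)$ are complex submanifolds. Thus $E_p$ and $E_q$ are irreducible holomorphic curves in the Kähler orbifold $X_t$.

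If $E_p=E_q$, then $\widetilde E_p$ meets exactly one translate of $\widetilde E_q$. If $E_p\ne E_q$, then $\widetilde E_p$ and $g\widetilde E_q$ are distinct irreducible curves for every $g$, so their intersection number is nonnegative. ∎

*Proof of Theorem 1.3.* For $k\ge1$, the element $1-\gamma^k$ has two terms of opposite signs. By Lemmas 3.6 and 5.1, $\omega_k$ admits no compatible invariant complex structure.

For $k=0$, the manifold $(W,\Omega_0)$ is Kähler and $U$ is a holomorphic Darboux ball. The manifold $M_0$ is obtained from it by toric cuts inside $U$. We check that each cut, if it is small enough, admits a toric Kähler structure which is unchanged outside a compact part of the chart.

We use the description of toric Kähler structures by symplectic potentials [Ab, Do]. Let $\ell_i\geq0$ be the primitive inequalities of the facets. A function $\mathcal G$ defines a compatible invariant complex structure if the following two conditions hold.

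- The difference $\mathcal G-c_0\sum\ell_i\log\ell_i$ is smooth up to the boundary, where $c_0>0$ is a normalizing constant.
- The function $\mathcal G$ has positive definite Hessian on the interior of the moment image and along the interior of each face.

Each of our cuts has the form $\ell\geq a$. Here $\ell$ is a nonnegative affine function which vanishes exactly on the compact face being blown up. Choose a cutoff function $\chi(\ell)$, independent of $a$, which equals $1$ near $\ell=0$ and has compact support in the chart. On the region $\ell\ge a$, replace $\mathcal G$ by
$$\mathcal G+c_0\,\chi(\ell)\big[(\ell-a)\log(\ell-a)-\ell\log\ell\big].$$
This has the required behavior at the new facet. The expression in brackets is convex, and it is $O(a)$ in $C^2$ on the part of the support of $\chi$ where $\chi\neq1$. So the Hessian conditions persist when $a$ is small.

In Section 3 each cut could be taken arbitrarily small after the previous ones had been fixed. Hence we may choose the sizes so that $\omega_0$ is Kähler for an invariant complex structure. ∎
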